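\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\GapP}{\mathsf{GapP}}
\newcommand{\CH}{\mathsf{CH}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}

\title[Bott-Samelson varieties and decomposition numbers]{Bott-Samelson varieties and the complexity of modular decomposition numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every prime $p$, computing the multiplicity of an indecomposable parity sheaf in the direct image from a generalized Bott-Samelson variety of type A is $\PSPACE$-complete. We deduce that the decomposition numbers of the symmetric groups, the weight multiplicities of the simple modules of $GL_n$ in positive characteristic, and the $p$-Kazhdan-Lusztig polynomials lie in the counting hierarchy if and only if this hierarchy equals $\PSPACE$. Unless that collapse occurs, none of them has a combinatorial formula, even one with signs. The proof encodes the ranks of exponentially large matrices in the cohomology rings of Bott-Samelson varieties.
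\end{abstract}

\maketitle

\section{Introduction}

A central open problem in modular representation theory is to determine the decomposition numbers $[S^\lambda:D^\mu]$ of the symmetric groups in characteristic $p$. By work of James \cite{Jam80} and Erdmann \cite{Erd96}, it is equivalent to finding the characters of the simple modules of the general linear groups. Conjectures of Lusztig and James predicted an answer in terms of Kazhdan-Lusztig polynomials when $p$ is not too small. Williamson \cite{Wil17a} disproved both conjectures with their expected bounds, by finding exceptional primes that are exponential in the rank.

The correct answer involves the $p$-Kazhdan-Lusztig polynomials, which record the stalks of parity sheaves \cite{Soe00,JMW14,RW18}. The ordinary Kazhdan-Lusztig polynomials are explicit signed sums \cite{Bre98}. The known ways to compute their $p$-analogues require ranks of large matrices \cite{JW17}, and it is natural to ask whether a formula exists for them as well.

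Complexity theory makes the question precise \cite{Pak22}. A function has a \emph{signed combinatorial formula} if it belongs to $\GapP$, that is, if it is a signed count of objects of polynomial size whose validity and sign can be computed in polynomial time. Formulas that nest a bounded number of such counts, with arbitrary polynomial-time operations in between, stay in the counting hierarchy $\CH$. The familiar numbers of characteristic zero, such as Littlewood-Richardson coefficients, characters of $S_n$ and Schubert structure constants, are hard to compute \cite{Nar06,IPP22,San26}, but all of them lie in $\GapP$. To our knowledge, no obstruction to such a formula was known in characteristic $p$.

For a word $\bJ=(J_1,\ldots,J_l)$ whose letters are sets of simple reflections of $S_N$, and for $x\in S_N$, let $m_p(\bJ;x)$ be the total multiplicity of the parity sheaf $\mathcal E_x$ in the direct image from the Bott-Samelson variety of $\bJ$ (see Section 2). Our first result determines the complexity of these numbers.

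\begin{thm}\label{main1}
For every prime $p$, computing $m_p(\bJ;x)$ is $\PSPACE$-complete under polynomial-time Turing reductions. The same holds when $p$ is part of the input, is written in unary, and satisfies $p>N$.
\end{thm}

Our second result concerns formulas. Write $\Delta(\lambda)$ and $L(\lambda)$ for the Weyl module and the simple module of a general linear group in characteristic $p$. Partitions and primes are written in unary.

\begin{thm}\label{main2}
Let $\phi$ be one of the following functions:
\begin{enumerate}
\item $(y,w)\mapsto {}^pP_{y,w}(1)$ on the symmetric groups, for any fixed prime $p$;
\item $(p,\lambda,\mu)\mapsto[\Delta(\lambda):L(\mu)]$;
\item $(p,\lambda,\mu)\mapsto\dim L(\lambda)_\mu$;
\item $(p,\lambda,\mu)\mapsto[S^\lambda:D^\mu]$.
\end{enumerate}
Then $\phi$ is computable in polynomial space, and $\mathsf P^{\#\mathsf P^{\phi}}=\PSPACE$. Hence $\phi$ lies in $\CH$ if and only if $\CH=\PSPACE$. If $\phi$ has a signed combinatorial formula, then $\PSPACE=\mathsf P^{\mathsf{PP}^{\mathsf{PP}}}$.
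\end{thm}

Our approach resembles the method of Lee \cite{Lee16}, who computes Chern-Schwartz-MacPherson classes of Schubert cells by passing from Weyl group elements to words and summing structure constants of Bott-Samelson varieties. We also pass to words, which need not be reduced. We arrange intersection numbers on a Bott-Samelson variety into a matrix and take its rank modulo $p$. The freedom in choosing the word is enough to encode any polynomial-space computation in these ranks.

The closest earlier work is that of Williamson \cite{Wil17a,Wil17b} and He and Williamson \cite{HW18}, where certain integers from the nil-Hecke algebra are realized as $1\times1$ intersection forms. The use of a smooth fiber and its Euler class is taken from \cite{Wil17b}. Our words extend the example of Kashiwara and Saito \cite{KS97} to arbitrary acyclic quivers; a related extension is due to McNamara \cite{McN18}. On the complexity side we use interpolation in the manner of Valiant \cite{Val79}, and the known hardness of determinants of succinctly given matrices (see \cite{GKP13}). Dimensions of algebras like those in Section 3 were shown to be $\#\mathsf P$-hard in \cite{GKPT17}.

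Section 2 collects the results that we quote. In Section 3 we attach an algebra to a quiver and show how to program it. In Section 4 we state, as Theorem \ref{real}, that its dimension is a multiplicity up to an explicit factor, and we deduce the hardness in Theorem \ref{main1}. Theorem \ref{real} is proved in Section 5. Section 6 completes the proofs of Theorems \ref{main1} and \ref{main2}, and Section 7 contains a further application and two questions.

\section{Parity sheaves and Bott-Samelson varieties}

Let $G=GL_N(\CC)$, let $B$ be the group of upper triangular matrices, and identify $G/B$ with the variety of complete flags in $\CC^N$. Sheaves and cohomology have coefficients in a field $\kk$ of characteristic $p$. We take $\kk=\mathbb F_p$ unless stated otherwise.

For a set $J$ of simple reflections, let $W_J\subset S_N$ be the subgroup it generates. The (generalized) \emph{Bott-Samelson variety} $Z_\bJ$ of a word $\bJ=(J_1,\ldots,J_l)$ consists of the sequences of complete flags $(F_0,\ldots,F_l)$ such that $F_0$ is the standard flag and the relative position of $(F_{i-1},F_i)$ lies in $W_{J_i}$. It is a tower of flag bundles. In $K$-theory, the relative tangent bundle of the $i$-th step is
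\begin{equation}\label{tangent}
\sum_{a<b,\ (a\,b)\in W_{J_i}}\Hom(\operatorname{gr}_aF_i,\operatorname{gr}_bF_i).
\end{equation}
Let $\psi:Z_\bJ\to G/B$ send a sequence to its last flag.

For $w\in S_N$, let $\mathcal E_w$ be the indecomposable parity sheaf supported on $\overline{BwB/B}$. The total dimension of its stalk at $yB$ is ${}^pP_{y,w}(1)$. The complex $\psi_*\kk$ is parity, so it is a direct sum of shifts of the sheaves $\mathcal E_x$ \cite[Section 4.1]{JMW14}. We define $m_p(\bJ;x)$ as the number of summands that are shifts of $\mathcal E_x$.

Let $\beta_y$ be the number of factorizations $y=u_1\cdots u_l$ with $u_i\in W_{J_i}$. It counts the torus fixed points in $\psi^{-1}(yB)$, so it is the total dimension of the stalk of $\psi_*\kk$ at $yB$. Thus $\beta_y=\sum_{x\ge y}{}^pP_{y,x}(1)\,m_p(\bJ;x)$. Inverting this unitriangular system gives
\begin{equation}\label{chains}
m_p(\bJ;x)=\sum_{x=y_0<\cdots<y_r}(-1)^r\,{}^pP_{y_0,y_1}(1)\cdots{}^pP_{y_{r-1},y_r}(1)\,\beta_{y_r}.
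\end{equation}

The opposite Schubert cell through $xB$ is a normal slice to $BxB/B$. Since $\psi$ is $B$-equivariant, the preimage $Z_x$ of this slice is smooth, and its normal bundle in $Z_\bJ$ is trivial of rank $\ell(x)$.

\begin{thm}\cite[Section 3]{JMW14}\label{jmw}
Let $F=\psi^{-1}(xB)$. Then $m_p(\bJ;x)$ is the rank of the form on $H_*(F)$ given by intersecting cycles in $Z_x$. In particular, if $F$ is smooth and connected, then $m_p(\bJ;x)$ is the rank of multiplication on $H^*(F)$ by the Euler class of the normal bundle of $F$ in $Z_x$.
\end{thm}

The next three statements connect parity sheaves with representations. The conjugate of a partition $\lambda$ is written $\lambda'$.

\begin{thm}\label{rep}\leavevmode
\begin{enumerate}
\item \cite[Theorem 1.2]{Soe00} Let $p>N$, $\rho=(N-1,\ldots,1,0)$ and $\lambda(y)=(p-1)\rho+y\rho$. Then $[\Delta(\lambda(y)):L(\lambda(w))]={}^pP_{y,w}(1)$ for $y,w\in S_N$.
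\item \cite{Erd96} Let $\lambda,\mu$ be partitions of $n$, and put $t(\nu)=p\nu+(p-1)(n-1,\ldots,1,0)$. Then $[\Delta(\lambda):L(\mu)]=[S^{t(\lambda')}:D^{t(\mu')}]$.
\item \cite{Jam80} If $\mu$ is $p$-regular, then $[S^\lambda:D^\mu]=[\Delta(\lambda'):L(\mu')]$.
\end{enumerate}
\end{thm}

The class $\CH$ is the union of $\mathsf{PP},\mathsf{PP}^{\mathsf{PP}},\ldots$, and it is contained in $\PSPACE$. An integer function of polynomial bit length \emph{lies in} $\CH$ if its bits can be decided in $\CH$. Relative to any oracle, $\GapP$ is closed under sums of exponentially many terms and products of polynomially many factors.

Ranks, bases of kernels and images, and solutions of linear systems over $\mathbb F_p$ can be computed in space polylogarithmic in $p$ and the size of the matrix \cite{Mul87,BGH82,Bor77}. So for exponentially large matrices, these operations take polynomial space, given access to the entries.

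\section{The Euler algebra of a quiver}

For a finite-dimensional commutative $\kk$-algebra $A$ and $f\in A$, put $A\langle f\rangle=A/\operatorname{Ann}(f)$. Its dimension is the rank of multiplication by $f$. We have
\begin{equation}\label{rules}
A\langle fg\rangle=A\langle f\rangle\langle g\rangle,\qquad (A\otimes C)\langle f\otimes g\rangle=A\langle f\rangle\otimes C\langle g\rangle.
\end{equation}
In particular, if $C$ is connected graded and $\omega$ is a nonzero element of its top degree, then
\begin{equation}\label{erase}
(A\otimes C)\langle f\otimes\omega\rangle=A\langle f\rangle.
\end{equation}

\begin{lem}\label{restrict}
Let $Y\subset X$ be smooth projective varieties such that $H^*(X)\to H^*(Y)$ is surjective. Then restriction identifies $H^*(X)\langle[Y]\rangle$ with $H^*(Y)$.
\end{lem}
\begin{proof}
We have $\int_X\alpha\beta[Y]=\int_Y\alpha\beta$. By Poincar\'e duality on $X$ and on $Y$, and by surjectivity, $\alpha[Y]=0$ if and only if $\alpha|_Y=0$.
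\end{proof}

\begin{definition}
A \emph{marked quiver} is a finite acyclic quiver $Q$ with integers $0<k_v<d_v$ at each vertex $v$. Let $X_Q=\prod_v\Gr(k_v,d_v)$, with tautological subbundles $\cS_v$ and quotient bundles $\cQ_v$. The \emph{Euler algebra} of $Q$ is $A_Q=H^*(X_Q)\langle e_Q\rangle$, where
\[
e_Q=\prod_{s\to t}c_{\mathrm{top}}\bigl(\Hom(\cS_s,\cQ_t)\bigr).
\]
The \emph{size} of $Q$ is $N(Q)=\sum_{s\to t}(d_s+d_t)$. Both the product and the sum run over the arrows.
\end{definition}

A \emph{port} is a sink with $(k_v,d_v)=(1,2)$. We denote a port and its class $c_1(\cQ_v)\in A_Q$ by the same letter; this class has square zero. If $k_s=1$ and $w=c_1(\cS_s^*)$, then an arrow from $s$ to a port $y$ contributes the factor $w+y$ to $e_Q$.

We enlarge quivers step by step, in such a way that ports remain ports. Adding an isolated port $z$ replaces $A_Q$ by $A_Q[z]/(z^2)$; we call this \emph{adjoining} $z$. An enlargement \emph{names} an element $a\in A_Q$ if it leaves the algebra unchanged and has a new port with class $a$. It \emph{multiplies by} $f$ if it replaces $A_Q$ by $A_Q\langle f\rangle$. These identifications are required to respect the classes of the old ports. In the following lemmas, the given ports need not be distinct.

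\begin{lem}\label{add}
If $a,b$ are ports with $ab=0$, we can name $a+b$ with a bounded increase in size. Hence for a port $y$ and an integer $c\ge1$, we can name $cy$ with an increase of $O(1+\log c)$.
\end{lem}
\begin{proof}
Add a vertex marked $(1,3)$ with hyperplane class $w$, a port $z$, and arrows from the new vertex to $a$, $b$ and $z$. Put $s=a+b$, so that $s^2=0$. The new algebra is $\bigl(A_Q[w,z]/(w^3,z^2)\bigr)\langle g\rangle$, where
\[
g=(w+a)(w+b)(w+z)=w^2(s+z)+wsz.
\]
Since $wg=zg=sg=w^2sz$, we have $w=z=s$ in the new algebra, so $A_Q$ maps onto it. The map is injective because the coefficient of $w^2z$ in $\alpha g$ is $\alpha$, for $\alpha\in A_Q$. The second claim follows from the binary expansion of $c$.
\end{proof}

In particular we can name $-y=(p-1)y$ and $0=py$ at a cost of $O(\log p)$. This is the only way in which the magnitude of $p$ affects the size.

\begin{lem}\label{elem}
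For ports $y_1,\ldots,y_r$ and $1\le s\le r$, we can multiply by the elementary symmetric polynomial $e_s(y_1,\ldots,y_r)$.
\end{lem}
\begin{proof}
After appending a port with class $0$, we may assume $s<r$. Let $d=2(r-s)+1$. Add vertices $\alpha,\beta,\gamma$ marked
\[
(1,d),\qquad (s+1,(s+1)d),\qquad (1,(s+1)d),
\]
with $s+1$ arrows $\alpha\to\beta$ and one arrow $\gamma\to\beta$. The $s+1$ coordinate inclusions $\CC^d\to\CC^d\otimes\CC^{s+1}$ and the identity of $\CC^d\otimes\CC^{s+1}$ give sections of the corresponding bundles. The first $s+1$ sections cut out transversally the locus $\cS_\beta=\cS_\alpha\otimes\CC^{s+1}$. Inside it, the last section cuts out transversally the locus $\cS_\gamma\subset\cS_\beta$, which is $\PP^{d-1}\times\PP^s$. By Lemma \ref{restrict}, the Euler algebra of these three vertices is
\[
C=\kk[w,u]/(w^d,u^{s+1}),\qquad c_1(\cS_\alpha^*)=w,\quad c_1(\cS_\gamma^*)=w+u.
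\]
Name each $-y_i$, and add arrows $\alpha\to y_i$ and $\gamma\to -y_i$. They contribute
\[
\prod_{i=1}^r(w+y_i)(w+u-y_i)=\prod_{i=1}^r\bigl(w(w+u)+uy_i\bigr)=\sum_{j=0}^r\bigl(w(w+u)\bigr)^{r-j}u^je_j(y).
\]
The terms with $j>s$ vanish because $u^{s+1}=0$. The terms with $j<s$ vanish because $2r-j$ exceeds the top degree $2r-s$ of $C$. The remaining term is $w^{d-1}u^se_s(y)$, and \eqref{erase} applies.
\end{proof}

\begin{lem}\label{quad}
For ports $a,b,c,d$, we can multiply by $ab+cd$.
\end{lem}
\begin{proof}
By Lemmas \ref{add} and \ref{elem}, we can multiply by any signed sum of ports. For odd $p$, use
\[
(a+b+c-d)(a+b-c+d)=2(ab+cd).
\]
Let $p=2$. Adjoin $z$ and multiply by $z+a+b$. This names $a+b$, because $(z+a+b)^2=0$ and the coefficient of $z$ in $\alpha(z+a+b)$ is $\alpha$. Name $c+d$ in the same way. Since
\[
(1+ta)(1+tb)\bigl(1+t(a+b)\bigr)=1+t^2ab,
\]
we have $e_2(a,b,a+b,c,d,c+d)=ab+cd$. Now apply Lemma \ref{elem}.
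\end{proof}

\begin{prop}\label{poly}
Let $f=m_1+\cdots+m_r$, where each $m_i$ is a product of $n\ge1$ ports. Then we can multiply by $f$. The enlargement can be constructed in polynomial time, and it increases the size by at most $(rn+1)^{O(1)}\log_2p$.
\end{prop}
\begin{proof}
First consider a binomial $a_1\cdots a_q+b_1\cdots b_q$ with $q\ge2$. Adjoin $t_j$ for $j\in\mathbb Z/q$. By Lemma \ref{quad} we can multiply by
\[
\prod_{j\in\mathbb Z/q}(t_ja_j+t_{j+1}b_j)=t_1\cdots t_q\,(a_1\cdots a_q+b_1\cdots b_q).
\]
The equality holds because every other term contains some $t_j^2$. By \eqref{erase}, we have multiplied by the binomial.

In general, adjoin $\tau$ and $t_{ij}$ for $1\le i\le r$ and $0\le j\le n$, and multiply by
\[
\prod_{i=1}^r(\tau m_i+t_{i0}\cdots t_{in})\ \prod_{j=0}^n(t_{1j}+\cdots+t_{rj}).
\]
Each factor is a homogeneous binomial or a linear form. Since $\tau^2=0$, a nonzero term uses $\tau m_i$ for at most one $i$. If it uses none, the linear forms kill it. If it uses $\tau m_i$, then the $j$-th linear form must contribute $t_{ij}$. So the product equals $f\,\tau\prod_{i,j}t_{ij}$, and \eqref{erase} applies.

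We have used polynomially many steps. Apart from those that name a negative or zero, each has polynomial cost independent of $p$.
\end{proof}

Let $\Sigma_1,\ldots,\Sigma_n$ be finite sets with at least two elements, and let $T:\prod_i\Sigma_i\to\{0,1\}$. For $S\subset\{1,\ldots,n\}$, view $T$ as a matrix with rows indexed by $\prod_{i\in S}\Sigma_i$ and columns indexed by $\prod_{i\notin S}\Sigma_i$. Denote its rank over $\kk$ by $\rank_ST$.

\begin{thm}\label{tensor}
Given the sets $\Sigma_i$ as lists and a Boolean circuit for $T$, we can construct in polynomial time a marked quiver $Q$ without isolated vertices such that
\[
\dim A_Q=\sum_{S\subset\{1,\ldots,n\}}\rank_ST.
\]
The size $N(Q)$ is at most $\log_2p$ times a polynomial, independent of $p$, in the length of these data.
\end{thm}
\begin{proof}
View the circuit as an acyclic network with three kinds of nodes. The $i$-th input node has a state $c\in\Sigma_i$, which determines the bits on its outgoing wires. A gate has at most two incoming wires; their values form its state and determine its outgoing bits. The final node has one incoming wire and a single state, in which that wire carries $1$. Each wire joins two nodes.

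Start from the empty quiver. Adjoin $y_{i,c}$ for $c\in\Sigma_i$, and $z_{\omega,0},z_{\omega,1}$ for each wire $\omega$. Put $\hat y_{i,c}=\prod_{c'\ne c}y_{i,c'}$. To a state of a node, in which the incident wires carry the bits $b_\omega$, attach the monomial
\[
\prod_{\omega\text{ incoming}}z_{\omega,b_\omega}\prod_{\omega\text{ outgoing}}z_{\omega,1-b_\omega},
\]
multiplied by $\hat y_{i,c}$ for the state $c$ of the $i$-th input node. The sum of these monomials over the states of a node is homogeneous. By Proposition \ref{poly}, we can multiply by all of these sums.

In their product, a wire contributes $z_{\omega,0}z_{\omega,1}$ if its two ends agree on its value, and $0$ otherwise. So the product is $f\prod_\omega z_{\omega,0}z_{\omega,1}$, where
\[
f=\sum_{\sigma}T(\sigma)\prod_{i=1}^n\hat y_{i,\sigma_i}.
\]
By \eqref{erase}, $\dim A_Q$ is the rank of multiplication by $f$ on $\kk[y_{i,c}]/(y_{i,c}^2)$. Every adjoined port has received an arrow, so no vertex is isolated.

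Grade this ring by $\mathbb Z^n$, giving $y_{i,c}$ the $i$-th unit vector as its degree. Then $f$ is homogeneous of degree $(|\Sigma_i|-1)_i$. It kills every component whose degree is not the indicator vector of a set $S$. The product $y_{i,c}\hat y_{i,c'}$ is zero for $c\ne c'$, and is the product of all variables with first index $i$ for $c=c'$. So on the component indexed by $S$, multiplication by $f$ has rank $\rank_ST$.
\end{proof}

\section{Application of the realization theorem}

Euler algebras are related to parity sheaves by the following theorem, which holds over any field $\kk$. Its proof is postponed to Section 5.

\begin{thm}\label{real}
Let $Q$ be a marked quiver without isolated vertices, and let $N=N(Q)$. In time polynomial in $N$, and independently of $\kk$, we can construct a word $\bJ$ for $S_N$ and an element $x\in S_N$ such that
\[
m_p(\bJ;x)=\dim A_Q\cdot\prod_v\bigl(k_v!\,(d_v-k_v)!\bigr)^{3\deg v}.
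\]
Here $\deg v$ is the number of arrows incident to $v$.
\end{thm}

\begin{example}
Take two vertices marked $(1,2)$ and two parallel arrows. Then $e_Q=(w+y)^2=2wy$, so $\dim A_Q$ is $0$ in characteristic $2$ and $1$ otherwise. Here $N=8$, and the construction gives $x=21654387$. This is the base point of the Kashiwara-Saito singularity \cite{KS97}.
\end{example}

\begin{lem}\label{succinct}
Fix a language in $\PSPACE$. From an input, we can construct in polynomial time a Boolean circuit for a nonzero matrix $M:\{0,1\}^m\times\{0,1\}^m\to\{0,1\}$ such that, over every field, $\rank M=2^m-1$ if and only if the input is accepted.
\end{lem}
\begin{proof}
Take a deterministic polynomial-space machine with a step counter. After deciding, it clears its tape and idles until the counter is maximal. It has one initial configuration $s$ and one final accepting configuration $t$. Encode configurations by $m\ge2$ bits, and let $U$ be the adjacency matrix of the successor relation.

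The counter makes $U$ nilpotent, so $\det(I+U)=1$. The entry $(I+U)^{-1}_{st}=\sum_j(-1)^j(U^j)_{st}$ is $\pm1$ if the machine accepts, and $0$ otherwise. Up to sign, this entry is the minor of $I+U$ that omits row $t$ and column $s$. Let $M$ be $I+U$ with that row and that column replaced by zeros.
\end{proof}

\begin{proof}[Proof of the hardness in Theorem \ref{main1}]
Let $M$ be as in Lemma \ref{succinct}, and view it as a function of $2m$ bits. Theorem \ref{tensor} gives a sum over all subsets $S$, from which we must isolate $S=\{1,\ldots,m\}$.

Call the pairs $\{i,i+1\}$ with $1\le i<2m$ and $i\ne m$ \emph{links}. For $\kappa\ge1$, let an element of $\Sigma_i$ consist of a bit $b_i$ and a label in $\{1,\ldots,\kappa\}$ for each link containing $i$. Let $T_\kappa$ equal $M(b_1,\ldots,b_{2m})$ if the two labels of every link agree, and $0$ otherwise.

The matrix of $T_\kappa$ for a set $S$ is the Kronecker product of the corresponding matrix of $M$ with one factor for each link. That factor is the $\kappa\times\kappa$ identity matrix if $S$ contains exactly one end of the link. Otherwise it is a nonzero row or column. Let $c(S)$ be the number of links with exactly one end in $S$. The quiver $Q_\kappa$ attached to $T_\kappa$ satisfies
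\[
\dim A_{Q_\kappa}=\sum_S\kappa^{c(S)}\rank_SM.
\]
This is a polynomial in $\kappa$ of degree at most $2m-2$. The sets with $c(S)=0$ are the empty set, the full set and the two halves. Hence the constant term is $2+2\rank M$.

By Theorem \ref{real}, the values at $\kappa=1,\ldots,2m-1$ are obtained from $2m-1$ multiplicities $m_p(\bJ;x)$. Interpolation over $\mathbb Q$ gives $\rank M$ and decides the input. This proves hardness for each fixed $p$.

All queries have $N\le D\log_2p$, where $D$ is a polynomial in the input length that does not depend on $p$. Let $p$ be the least prime greater than $\max(16,D^2)$. It has polynomial magnitude, and $D\log_2p<p$. This proves hardness under the restriction $p>N$.
\end{proof}

\section{Relationship between Euler algebras and Bott-Samelson varieties}

This section proves Theorem \ref{real}.

\subsection{The word}
Order the vertices of $Q$ so that the target of every arrow precedes its source, and order the arrows arbitrarily. Let $H$ be the set of pairs $h=(v,a)$ in which $v$ is an end of the arrow $a$. We picture $h$ as an entry in row $v$ and column $a$ of a matrix. The \emph{row order} on $H$ compares $v$ first and then $a$. The \emph{column order} compares $a$ first and then $v$.

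Put $V_h=\CC^{d_v}$ and $k_h=k_v$. Identify $\CC^N$ with $\bigoplus_hV_h$, listed in row order. For a tuple $f=(f_h)$ of complete flags in the spaces $V_h$, let $R(f)$ and $C(f)$ be the complete flags in $\CC^N$ obtained by concatenating the $f_h$ in row order and in column order. Let $f^+$ and $f^-$ be the tuples of standard and opposite flags. Then $R(f^+)$ is the standard flag. Define $\pi,x\in S_N$ by
\[
C(f^+)=\pi B,\qquad C(f^-)=xB.
\]
We have $\ell(x)=\ell(\pi)+\sum_h\dim\Fl(V_h)$. The group $\prod_hGL(V_h)$ is transitive on tuples, so $(R(f),C(f))$ has relative position $\pi$ for every $f$.

The row order divides the positions $1,\ldots,N$ into blocks, one for each $h$, and the blocks are grouped into rows. Define three sets of simple reflections:
\begin{itemize}
\item $K$ consists of those that stay inside a block;
\item $I$ consists of those that stay inside a row;
\item $J$ is obtained from $I$ by deleting the $k_h$-th simple reflection of each block $h$.
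\end{itemize}
Define $K',I',J'$ in the same way from the column order and the columns. The two orders agree on each row and on each column. Therefore $\pi$ is the minimal element of $W_I\pi W_{I'}$. Choose a reduced word $s_{i_1}\cdots s_{i_r}$ for $\pi$, and set
\[
\bJ=\bigl(K,\ J,\ \{s_{i_1}\},\ldots,\{s_{i_r}\},\ J',\ K'\bigr).
\]

\subsection{The fiber}
For a point of $Z_\bJ$, write $E_1,E_2,E_3,E_4$ for the flags reached after $K$, after $J$, after the reduced word, and after $J'$.

\begin{lem}\label{fiber}
The fiber $F=\psi^{-1}(xB)$ is the variety of triples $(f',f,f'')$ such that, for every $h$, the flags $f'_h,f_h,f''_h$ have the same subspace $S_h$ of dimension $k_h$. The identification is
\[
E_1=R(f'),\qquad E_2=R(f),\qquad E_3=C(f),\qquad E_4=C(f'').
\]
\end{lem}
\begin{proof}
Take a point of $F$. The conditions for $K$ and $K'$ say that $E_1=R(f')$ and $E_4=C(f'')$ for some tuples $f',f''$. Put
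\[
\mathcal R_v=\bigoplus_{v'\le v}V_{(v',a')},\qquad \mathcal C_a=\bigoplus_{a'\le a}V_{(v',a')},
\]
where the sums run over elements $(v',a')$ of $H$. Since $J\subset I$ and $J'\subset I'$, the flag $E_2$ contains every $\mathcal R_v$ and the flag $E_3$ contains every $\mathcal C_a$. So the relative position of $(E_2,E_3)$ lies in $W_I\pi W_{I'}$. It is also at most $\pi$ in the Bruhat order, because the two flags are joined by a reduced word for $\pi$. By minimality it equals $\pi$. In particular, the flags between $E_2$ and $E_3$ are uniquely determined.

Choose $g\in G$ with $(E_2,E_3)=g\,(R(f^+),C(f^+))$. Then $g$ preserves every $\mathcal R_v$ and $\mathcal C_a$, so
\[
gV_{(v,a)}\subset\mathcal R_v\cap\mathcal C_a=\bigoplus_{v'\le v,\ a'\le a}V_{(v',a')}.
\]
Thus $g$ is block upper triangular for both orders. Let $f$ be the image of $f^+$ under the diagonal blocks of $g$. Then $E_2=R(f)$ and $E_3=C(f)$.

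The condition for $J$ now says exactly that $f'_h$ and $f_h$ share their subspace of dimension $k_h$. The condition for $J'$ says the same of $f_h$ and $f''_h$. Conversely, every such triple gives a point of $F$.
\end{proof}

So $F$ is itself a Bott-Samelson variety, for the group $\prod_hGL(V_h)$. It is a bundle over $X=\prod_h\Gr(k_h,V_h)$ with fiber $\prod_h\bigl(\Fl(\cS_h)\times\Fl(\cQ_h)\bigr)^3$.

\subsection{The Euler class}
Write $h\prec h'$ if $h'$ immediately follows $h$ within a row or within a column, and put
\[
\mathcal N=\bigoplus_{h\prec h'}\Hom(\cQ_h,\cS_{h'}).
\]

\begin{lem}\label{euler}
The Euler class of the normal bundle of $F$ in $Z_x$ is the pullback of $c_{\mathrm{top}}(\mathcal N)$ from $X$.
\end{lem}
\begin{proof}
We restrict \eqref{tangent} to $F$ for each letter of $\bJ$.

The letter $K$ gives the tangent bundle of $\prod_h\Fl(V_h)$ at $f'$.

For $J$, the pairs of positions in the same block give the relative tangent bundle of $\prod_h\Fl(\cS_h)\times\Fl(\cQ_h)$ at $f$. The other pairs give the summands of $\mathcal N$ that come from rows. Likewise, $J'$ gives that relative tangent bundle at $f''$, together with the summands of $\mathcal N$ that come from columns.

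Along the reduced word, the graded pieces of the flags are the line bundles $\operatorname{gr}_if_h$ in varying orders, and each inversion of $\pi$ is used once. These letters therefore give the sum of the trivial bundles $\Hom(V_{h'},V_h)$, over the pairs with $h$ before $h'$ in row order and after $h'$ in column order. The rank of this sum is $\ell(\pi)$.

The letter $K'$ gives a trivial bundle of rank $\sum_h\dim\Fl(V_h)$, because the last flag is constant on $F$.

By Lemma \ref{fiber}, the three tangent bundles above add up to $[TF]$. So in $K$-theory,
\[
[TZ_\bJ|_F]=[TF]+[\mathcal N]+\ell(x).
\]
The normal bundle of $Z_x$ in $Z_\bJ$ is trivial of rank $\ell(x)$. Hence the normal bundle of $F$ in $Z_x$ has the same rank and Chern classes as $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
The ring $H^*(F)$ is free over $H^*(X)$, and its rank is the product in the statement. By Theorem \ref{jmw} and Lemma \ref{euler}, it remains to show that $H^*(X)\langle c_{\mathrm{top}}(\mathcal N)\rangle\cong A_Q$. We may replace $\mathcal N$ by its dual, since this changes only the sign of the class.

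For $h\prec h'$ in a row, the identity map $V_{h'}\to V_h$ gives a section of $\Hom(\cS_{h'},\cQ_h)$. Together these sections vanish transversally on the locus where $S_h$ is constant along each row. This locus is $X_Q$, and $H^*(X)\to H^*(X_Q)$ is surjective.

The column of an arrow $a:s\to t$ consists of $(t,a)\prec(s,a)$. Its summand of $\mathcal N^*$ restricts to $\Hom(\cS_s,\cQ_t)$ on $X_Q$. Now Lemma \ref{restrict} and \eqref{rules} give $H^*(X)\langle c_{\mathrm{top}}(\mathcal N)\rangle\cong H^*(X_Q)\langle e_Q\rangle$.
\end{proof}

\section{Relation with decomposition numbers}

We first prove the upper bounds. This completes the proof of Theorem \ref{main1}.

\begin{lem}\label{upper}
The numbers $m_p(\bJ;x)$ and the four functions in Theorem \ref{main2} are computable in polynomial space, even when $p$ is part of the input.
\end{lem}
\begin{proof}
The positive roots of $GL_N$ are pairwise linearly independent in $\kk^N$ for every $p$. Under this condition, Fiebig and Williamson \cite{FW14} prove that ${}^pP_{y,w}(1)$ is the rank of the stalk at $y$ of the Braden-MacPherson sheaf on the Bruhat graph of $[e,w]$. These stalks are graded free modules over $\kk[x_1,\ldots,x_N]$, and they are constructed by decreasing length. The stalk at $y$ is the minimal free cover of the image of the sections over $\{z>y\}$ in the sum of the modules on the edges going up from $y$.

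The stalks of $\mathcal E_w$ are summands of the cohomology of the fibers for a reduced word of $w$. So the free modules have rank at most $2^{\ell(w)}$ and generators of degree at most $\ell(w)$. We may discard all higher degrees, and then all spaces involved have dimension $2^{N^{O(1)}}$. There are at most $\binom N2$ rounds, one for each length. Each round computes kernels, images and complements from the output of the earlier rounds. Recomputing the entries of that output whenever they are needed takes polynomial space in total. This handles ${}^pP_{y,w}(1)$, and \eqref{chains} then handles $m_p(\bJ;x)$.

Next let $\lambda$ be a partition of $n$ and let $V=\kk^n$. The standard maps $D^\lambda V\to\Lambda^{\lambda'}V\to\operatorname{Sym}^\lambda V$, between tensor products of divided, exterior and symmetric powers, have the Weyl module and the dual Weyl module as their images \cite{ABW82}. Their composite is nonzero in weight $\lambda$, so its image is $L(\lambda)$. Its matrix entries are signed counts of fillings of $\lambda$. Thus $\dim L(\lambda)_\mu$ is a rank that can be computed in polynomial space.

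The Kostka numbers satisfy
\begin{equation}\label{kostka}
K_{\lambda\nu}=\sum_\mu[\Delta(\lambda):L(\mu)]\dim L(\mu)_\nu.
\end{equation}
The matrix $(\dim L(\mu)_\nu)$ is unitriangular for the dominance order, whose chains have length at most $n^2$. Inverting it as in \eqref{chains} shows that function (2) is in $\GapP$ relative to function (3). So (2) is computable in polynomial space. By Theorem \ref{rep}(3), so is (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Lemma \ref{upper} gives $\mathsf P^{\#\mathsf P^\phi}\subset\PSPACE$. For the converse, it is enough to show that the multiplicities queried in Section 4 are in $\GapP^\phi$.

The chains in \eqref{chains} have length at most $\binom N2$, and $\beta_y$ is a $\#\mathsf P$ function of $(\bJ,y)$. So it suffices that ${}^pP_{y,w}(1)$ be in $\GapP^\phi$. In case (1) this is immediate.

In the other cases we use the queries with $p>N$. By Theorem \ref{rep}(1), the number ${}^pP_{y,w}(1)$ is a value of function (2) at partitions of $p\binom N2$. By Theorem \ref{rep}(2), it is also a value of function (4) at partitions of polynomial size. By the inversion of \eqref{kostka}, it is in $\GapP$ relative to function (3). This proves $\mathsf P^{\#\mathsf P^\phi}=\PSPACE$.

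If $\phi$ lies in $\CH$, this equality gives $\PSPACE\subset\CH$. The converse follows from Lemma \ref{upper}. Finally, a $\GapP$ function can be computed in polynomial time with a $\mathsf{PP}$ oracle, which gives the last assertion.
\end{proof}

\section{Concluding remark}

Kontorovich, McNamara and Williamson \cite[Appendix]{Wil17a} used sieve methods to show that some exceptional primes grow exponentially with the rank. Theorem \ref{real} gives an elementary argument that applies to every prime.

\begin{thm}
There is a constant $c$ such that for every prime $p$, there are $N\le c\log p$ and $y,w\in S_N$ with ${}^pP_{y,w}(1)\ne P_{y,w}(1)$.
\end{thm}
\begin{proof}
The construction in Lemma \ref{add} does not depend on the field. Start with one port $y$ and name $py$. Then add a vertex marked $(1,2)$, with class $w$ and two arrows to the port $py$. The resulting quiver has size $O(\log p)$, and its Euler algebra is
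\[
\bigl(\kk[w,y]/(w^2,y^2)\bigr)\langle 2p\,wy\rangle.
\]
This has dimension $1$ over $\mathbb Q$ and dimension $0$ over $\mathbb F_p$. By Theorem \ref{real} and \eqref{chains}, some stalk differs between the two fields.
\end{proof}

Two questions are not answered here. In cases (2), (3) and (4) of Theorem \ref{main2}, the prime grows with the input, because Soergel's theorem requires $p>N$. We do not know whether these cases hold for a fixed prime. Also, \eqref{chains} uses exponentially many values of $\phi$. It would be interesting to know whether the functions in Theorem \ref{main2} are $\PSPACE$-hard under polynomial-time reductions, as the multiplicities $m_p(\bJ;x)$ are.

\end{document}
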